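# The cohomology of character varieties of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology ring of the character variety $G^r/\!\!/G$, with its mixed Hodge structure, for every connected complex reductive group $G$ and every $r$. In particular we give a closed formula for all its Betti numbers. We also show that its compactly supported cohomology is of Hodge–Tate type, and we compute its $E$-polynomial. The answers depend only on the Weyl group with its reflection representation. This proves the Langlands duality conjecture of Florentino, Nozad and Zamora.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal compact subgroup $K$, and let $r\ge1$. The character variety of the free group of rank $r$ is the quotient $\mathfrak X_r(G)=G^r/\!\!/G$ by simultaneous conjugation. It is homotopy equivalent to $K^r/K$ [FL].

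All cohomology has rational coefficients. A mixed Hodge structure is *Hodge–Tate* if $h^{a,b}=0$ for $a\ne b$. The $E$-polynomial of a variety is $\sum(-1)^m h^{a,b}(H^m_c)\,u^av^b$, and we write $q=uv$.

### Two problems and what was known

**Betti numbers.** Baird [Ba1] computed the Poincaré polynomial of $\mathfrak X_r(\mathrm{SL}_2)$. Florentino and Lawton [FL] showed that $\mathfrak X_2(\mathrm{SL}_3)\simeq S^8$. Lawson [La] determined the limit of $\mathrm U(n)^r/\mathrm U(n)$ as $n\to\infty$, and low homotopy groups are studied in [FLR]. To my knowledge, the Betti numbers for general $r$ were not known for any simple group of rank at least two. These varieties are singular and noncompact, so their Betti numbers cannot be read off from point counts.

**Langlands duality.** Florentino, Nozad and Zamora [FNZ] conjectured that, for Langlands dual groups $G$ and $G^\vee$, the varieties $\mathfrak X_r(G)$ and $\mathfrak X_r(G^\vee)$ are of Hodge–Tate type and have the same $E$-polynomial.

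The $E$-polynomial was known for $\mathrm{SL}_2$ [CL], for $\mathrm{SL}_3$ [LM], and for $\mathrm{GL}_n$ and $\mathrm{PGL}_n$ [MR]. The paper [FNZ] proves the equality for $\mathrm{SL}_n$ and $\mathrm{PGL}_n$, and records the Hodge–Tate property as open even for $\mathrm{SL}_n$ with $n\ge4$. For other types, [GZ] gives a stratification that reduces the comparison to irreducible loci. See [Za] for a 2026 survey.

We solve both problems for all $G$.

### Notation

Let $T$ be a maximal torus such that $T_c=T\cap K$ is maximal in $K$. Let $W$ be the Weyl group and $\mathfrak t=X_*(T)\otimes\mathbb Q$.

A *flat* is an intersection of root hyperplanes in $\mathfrak t$, including $\mathfrak t$ itself. A flat $Y$ determines a subtorus $S_Y\subset T$, its centralizer $L_Y$, and the Weyl group $W_Y$ of $L_Y$. Let $\mathcal L^w$ be the set of flats stable under $w\in W$. For a function $f$ of pairs $(Y,w)$ with $Y\in\mathcal L^w$, put
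$$\langle f\rangle=\frac1{|W|}\sum_{w\in W}\ \sum_{Y\in\mathcal L^w}f(Y,w).$$
Define polynomials $c_{Y,w}(x)$ by Möbius inversion of
$$\sum_{Z\in\mathcal L^w,\ Z\subset Y}c_{Z,w}(x)=\det(1-xw\,|\,Y).\tag{1}$$
Choose homogeneous free generators $f_i$ of $\mathbb C[\mathfrak t]^{W_Y}$, of degrees $d_i$, with $wf_i=\epsilon_if_i$. Let $D(Y,w)$ be the multiset of pairs $(d_i,\epsilon_i)$. Set
$$\Phi_G(x,z)=\Big\langle\frac{c_{Y,w}(x)}{\det(1-xw\,|\,\mathfrak t)}\prod_{(d,\epsilon)\in D(Y,w)}(1+\epsilon zx^{d-1})^r\Big\rangle .$$

### Results

**Theorem A.** *Suppose that the Lie algebra of $G$ is simple of rank $\ell$. Then $H^m(\mathfrak X_r(G))\cong\bigoplus_j\mathbb Q(-j)^{b_{m,j}}$, where*
$$\sum_{m,j} b_{m,j}\,t^mq^j=1+(-t)^\ell\big(\Phi_G(qt^2,qt)-1\big).$$
*All products of classes of positive degree vanish.*

*In general, let $G_1,\dots,G_s$ be the simple factors of the adjoint group of $G$. There is an isomorphism of graded rings and of mixed Hodge structures*
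$$H^*(\mathfrak X_r(G))\cong H^*(Z(G)^\circ)^{\otimes r}\otimes\bigotimes_iH^*(\mathfrak X_r(G_i)).$$

Setting $q=1$ gives the Poincaré polynomial. In type A there is a generating function. Let $\psi_k$ raise the variables $s,x,y$ to the $k$-th power, let $\operatorname{Exp}f=\exp\sum_{k\ge1}\psi_k(f)/k$, and let $\operatorname{Log}$ be its inverse.

**Corollary B.**
$$1+(1-y)^r\sum_{n\ge1}\Phi_{\mathrm{SL}_n}(x,-y)\,s^n=\operatorname{Exp}\Big((1-x)\operatorname{Log}\sum_{n\ge0}s^n\prod_{i=1}^n\frac{(1-yx^{i-1})^r}{1-x^i}\Big).$$

To state the second theorem, fix a pair $(Y,w)$ and a chamber of the reflection group $W_Y$. Let $\Delta$ be its set of walls, and let $w'$ be the unique element of $wW_Y$ preserving it. For $J\subset\Delta$, let $Y_J$ be the intersection of the walls in $J$. Let $N_Y$ be the number of reflections in $W_Y$. Put
$$a_{Y,w}(q)=q^{(r-1)N_Y}\sum_{J\subset\Delta,\ w'J=J}(-1)^{\dim (Y_J)^{w'}}\prod_{(d,\epsilon)\in D(Y_J,w')}(q^d-\epsilon)^{r-1}.$$

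**Theorem C.** *For every connected reductive $G$, the cohomology $H^*_c(\mathfrak X_r(G))$ is Hodge–Tate, and*
$$E(\mathfrak X_r(G))=\big\langle c_{Y,w}(q)\,a_{Y,w}(q)\big\rangle .$$

These formulas involve only the reflection group $(W,\mathfrak t)$, whose isomorphism class is the same for $G$ and $G^\vee$. This gives:

**Corollary D.** *The conjecture of Florentino, Nozad and Zamora holds for every connected reductive $G$. Moreover, $H^*(\mathfrak X_r(G))\cong H^*(\mathfrak X_r(G^\vee))$ as graded rings with mixed Hodge structure.*

We do not compute the individual compactly supported Betti numbers, and we do not claim an equality in the Grothendieck ring of varieties.

### Examples

For $\mathrm{SL}_2$ we get
$$\Phi=\frac{(1+zx)^r}{1-x^2}-\frac x2\Big(\frac{(1+z)^r}{1-x}-\frac{(1-z)^r}{1+x}\Big),$$
which recovers Baird's formula. For $\mathrm{SL}_3$ we get
$$\begin{aligned}\Phi={}&\frac{(1+zx)^r(1+zx^2)^r}{(1-x^2)(1-x^3)}-\frac{x(1+z)^r(1+zx)^r}{(1-x)(1-x^2)}\\&+\frac{x(1+x)(1+z)^{2r}}{6(1-x)^2}+\frac{x(1-z^2)^r}{2(1+x)}+\frac{x(1+x)(1-z+z^2)^r}{3(1+x+x^2)}.\end{aligned}$$

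| $G$ | $r$ | Poincaré polynomial of $\mathfrak X_r(G)$ |
|---|---|---|
| $\mathrm{SL}_3$ | 2 | $1+t^8$, as in [FL] |
| $\mathrm{SL}_3$ | 3 | $1+6t^8+3t^{10}+3t^{11}+t^{12}+3t^{13}+t^{16}$ |
| $\mathrm{Sp}_4$ | 2 | $1+2t^7+t^{10}$ |
| $G_2$ | 2 | $1+2t^7+t^8+t^{10}+2t^{11}+t^{14}$ |

For $\mathrm{SL}_2$ and $\mathrm{SL}_3$, Theorem C recovers the formulas of [CL] and [LM].

### Method

In using stabilizer strata and Weyl group equivariance, we follow the work of González-Prieto, Martínez and Muñoz on torus links [GMM]. They put some generators in normal form, divide the remaining generators by the stabilizer, and keep track of the normalizer equivariantly. When the stabilizer is $T$, this leads to torus quotients (their $\lambda$-character varieties with $\lambda=(1,\dots,1)$), which they compute stratum by stratum in ranks two and three.

We show that in rational cohomology a similar reduction to torus quotients holds globally, and not only over one stratum (§2). The main new step is a purity theorem for the resulting quotients (§3). It lets a computation over stabilizer strata determine the individual Betti numbers (§4). Theorem C is proved in §§5–6, and Corollary B in §7.

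## 2. Reduction to torus quotients

We use two classical theorems.

**(KN)** [Ne, Sc]. Let a reductive group $H$, with maximal compact subgroup $H_c$, act on an affine variety $X$. Then $X$ deformation retracts onto its Kempf–Ness set, $H_c$-equivariantly and along the fibres of $X\to X/\!\!/H$. The quotient of that set by $H_c$ is homeomorphic to $X/\!\!/H$. Hence $X/H_c\to X/\!\!/H$ is a homotopy equivalence over every open subset of $X/\!\!/H$.

**(O)** [Ol]. The quotient of a $\mathbb Q$-acyclic compact manifold by a smooth action of a compact Lie group is $\mathbb Q$-acyclic.

Recall also that the manifold of maximal tori of a compact connected Lie group is $\mathbb Q$-acyclic. Our use of this fact follows [Ba2].

Put $A=G/T$, an affine variety with commuting actions of $G$ on the left and $W$ on the right. Put
$$\mathcal C_r=A^r/\!\!/G\cong A^{r-1}/\!\!/T .$$

**Lemma 1.**

(a) *For an affine $G$-variety $X$, pullback gives an isomorphism $H^*(X/\!\!/G)\cong H^*(X/\!\!/T)^W$. The same holds over every open subset of $X/\!\!/G$.*

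(b) *The map $A\times T\to G$, $(gT,t)\mapsto gtg^{-1}$, induces an isomorphism of rings and of mixed Hodge structures*
$$H^*(\mathfrak X_r(G))\cong\big(H^*(\mathcal C_r)\otimes H^*(T^r)\big)^{W^r}.\tag{2}$$

*Proof.* Suppose $f:X'\to X$ is a proper $K$-map whose fibres are $\mathbb Q$-acyclic compact manifolds, on which the stabilizers act smoothly. The fibres of $X'/K\to X/K$ are the spaces $f^{-1}(x)/K_x$, which are $\mathbb Q$-acyclic by (O). By proper base change, $X'/K\to X/K$ induces an isomorphism in cohomology over every open set.

For (a), apply this to the projection $K/N_K(T_c)\times X\to X$. The orbit space of the source is $(X/T_c)/W$. Now use (KN) for $G$ and for $T$.

In (b) the map $\mathcal C_r\times T^r\to\mathfrak X_r(G)$ is algebraic, so we need only check that (2) is bijective. The inclusions $K\subset G$ and $K/T_c\subset A$ are $K$-equivariant homotopy equivalences. By (KN), it suffices to apply the first paragraph to the $r$-th power of
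$$(K/T_c\times T_c)/W\longrightarrow K .$$
The fibre of this map over $g$ is the set of maximal tori of $K$ containing $g$. This is the manifold of maximal tori of $C_K(g)^\circ$, so it is $\mathbb Q$-acyclic. ∎

## 3. A purity theorem

Say that a graded mixed Hodge structure $H^*$ has **level $k$** if each $H^m$ is a direct sum of copies of $\mathbb Q(-(m-k)/2)$, and is zero when $m-k$ is odd. This property passes to subquotients and to extensions.

**Theorem 2.** *If the Lie algebra of $G$ is simple of rank $\ell$, then the reduced cohomology $\widetilde H^*(\mathcal C_r)$ has level $\ell$ for all $r\ge1$.*

### Hodge structures on orbit spaces

For a torus $T$ acting on a smooth variety $X$, write $h^*_T(X)=H^*(X/T_c)$. This is the cohomology of the orbit space, not equivariant cohomology.

By Sumihiro's theorem, $X$ has a finite cover by $T$-stable affine open sets. Let $U_\bullet$ be its Čech nerve. By (KN), $h^*_T(X)$ is the cohomology of the simplicial variety $U_\bullet/\!\!/T$. It therefore carries a mixed Hodge structure [De].

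Passing to refinements shows that this structure is independent of the cover. It also shows that it is functorial for morphisms that are equivariant with respect to a homomorphism of tori. The same holds for the relative groups $h^*_T(X,X')$, with $X'$ open and $T$-stable, and for their long exact sequences. For affine $X$ we recover $H^*(X/\!\!/T)$.

Let $\chi\neq0$ be a character of $T$, let $\mathbb C_\chi$ be the corresponding line, and let $S=(\ker\chi)^\circ$. Restriction to $X\times\{1\}$ gives an isomorphism
$$h_T^*(X\times\mathbb C_\chi^\times)\cong h_S^*(X),\tag{3}$$
and likewise for pairs. Indeed, the orbit space on the left is $X/(T_c\cap\ker\chi)\times\mathbb R_{>0}$. The finite group $(T_c\cap\ker\chi)/S_c$ acts trivially on $H^*(X/S_c)$, because its action extends to the connected group $T_c/S_c$.

The next lemma is a Hodge-theoretic form of the deletion–contraction argument of Hughes and Swartz [HS].

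**Lemma 3.** *Let $V$ be a representation of a torus $T$ whose weights span a space of dimension $k$. Put $e_T(V)=h^*_T(V,V\smallsetminus0)$.*

(a) *If $V=V'\oplus\mathbb C_\chi$ and $\chi$ is not in the span of the weights of $V'$, then $e_T(V)=0$.*

(b) *In all cases, $e_T(V)$ has level $k$.*

*Proof.* (a) Some circle in $T_c$ acts trivially on $V'$ and nontrivially on $\mathbb C_\chi$. Hence $V/T_c=V'/T_c\times[0,\infty)$. This cone and the complement of its vertex are both contractible.

(b) We use induction on $\dim V$, for all tori at once. If all weights vanish, then $e_T(V)$ is $\mathbb Q(-\dim V)$ in degree $2\dim V$, which has level $0$.

Otherwise write $V=V'\oplus\mathbb C_\chi$ with $\chi\ne0$, and put $S=(\ker\chi)^\circ$. By (a) we may assume that the weights of $V'$ span a space of dimension $k$ containing $\chi$. Their restrictions to $S$ then span a space of dimension $k-1$. By excision and (3), the triple $(V,\ V\smallsetminus0,\ V\smallsetminus\mathbb C_\chi)$ gives an exact sequence
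$$e_S^{m-1}(V')\to e_T^m(V)\to e^m_T(V').$$
By induction, both outer terms are sums of copies of $\mathbb Q(-(m-k)/2)$. ∎

For the rest of this section, the Lie algebra of $G$ is simple of rank $\ell$. Let $\mathcal B$ be the flag variety of $G$.

**Lemma 4.** *For every root $\alpha$, the group $h^*_T(\mathcal B^r\times\mathbb C_\alpha,\ \mathcal B^r\times\mathbb C_\alpha^\times)$ has level $\ell$.*

*Proof.* Choose a positive system $R^+$ for which $\alpha$ is dominant, and let $B\supset T$ be the corresponding Borel subgroup. Every simple root occurs in $\alpha$ with nonzero coefficient. Otherwise, since the Dynkin diagram is connected, some simple root outside the support of $\alpha$ would be adjacent to that support. It would pair negatively with $\alpha$, contradicting dominance.

Consider a $B$-orbit in $\mathcal B$. The big cell centred at its $T$-fixed point is a product of root subgroups. So it is $T$-isomorphic to a representation $V^+\oplus V^-$, in which the orbit is $V^+$. The weights of $V^-$ are the negatives of the roots in $R^+\cap v(-R^+)$, for some $v\in W$. If $v=s_{\beta_1}\cdots s_{\beta_p}$ is a reduced word, these roots are
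$$s_{\beta_1}\cdots s_{\beta_{j-1}}(\beta_j),\qquad 1\le j\le p.$$
Their span is the span of the simple roots $\beta_1,\dots,\beta_p$.

Order the $B^r$-orbits $O_1,O_2,\dots$ of $\mathcal B^r$ by non-increasing dimension. Then $U_i=O_1\cup\dots\cup O_i$ is open and $O_i$ is closed in it. Taking products of big cells gives a chart $V_i^+\oplus V_i^-$ in which $O_i=V_i^+$. This chart lies in $U_i$, because a one-parameter subgroup of $T$ contracts it to a point of $O_i$. The weights of $V_i^-$ have the same span as some set $J_i$ of simple roots.

Filter $\mathcal B^r\times\mathbb C_\alpha$ by the open sets
$$(U_i\times\mathbb C_\alpha)\cup(\mathcal B^r\times\mathbb C_\alpha^\times),\qquad i\ge 0.$$
By excision and contraction of $V_i^+$, the $i$-th relative group is $e_T(V_i^-\oplus\mathbb C_\alpha)$. There are two cases.

- If $J_i$ contains all simple roots, this group has level $\ell$ by Lemma 3(b).
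- Otherwise $\alpha$ is not in the span of $J_i$, and the group vanishes by Lemma 3(a).

The lemma follows from the long exact sequences of the filtration. ∎

*Proof of Theorem 2.* The variety $\mathcal C_1$ is a point. Assume the theorem for $r$. The projection $A\to\mathcal B$ is algebraic and is a $K$-equivariant homotopy equivalence. Thus
$$H^*(\mathcal C_{r+1})=H^*(A^r/\!\!/T)\cong h_T^*(\mathcal B^r)$$
as mixed Hodge structures. Let $W$ act here through the diagonal left action of $N_K(T_c)$.

By Lemma 1(a), the invariant part is $H^*(\mathcal C_r)$, to which the induction hypothesis applies. Since reflections generate $W$, the complementary summand is the sum of the images of the operators $1-s_\alpha$. It remains to show that each such image has level $\ell$.

Put $S=(\ker\alpha)^\circ$. By (3) there is an exact sequence
$$h^m_T(\mathcal B^r\times\mathbb C_\alpha,\ \mathcal B^r\times\mathbb C^\times_\alpha)\to h^m_T(\mathcal B^r)\to h^m_S(\mathcal B^r).$$
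The second map is pullback along $\mathcal B^r/S_c\to\mathcal B^r/T_c$. The reflection $s_\alpha$ has a representative in the connected group $C_K(S_c)$, which acts on $\mathcal B^r/S_c$. This representative therefore acts trivially on $h^*_S(\mathcal B^r)$. So the image of $1-s_\alpha$ lies in the kernel of the second map. That kernel has level $\ell$ by Lemma 4. ∎

## 4. Stabilizer strata and the proof of Theorem A

### The stratification

Let $X$ be either $A^r$, with $T$ acting on the left, or $G^r$, with $T$ acting by conjugation. Let $S\subset T$ be a subtorus and $L=C_G(S)$. Then
$$G^S=L,\qquad A^S=\{gT: gTg^{-1}\subset L\}=L\,N_G(T)/T.$$
We have $L=L_Y$ for a flat $Y$, and then $S\subset S_Y$ and $X^S=X^{S_Y}$. It follows that the identity component of every stabilizer is one of the tori $S_Y$. It also follows that the family of fixed loci $X^Y:=X^{S_Y}$ is closed under intersection.

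Put $\partial X^Y=\bigcup_{Z\supsetneq Y}X^Z$. We need two facts.

**(S1)** Filter $X^Y$ by the closed subvarieties $\bigcup_{Z\supset Y,\ \dim Z\ge i}X^Z$. By excision, the $i$-th relative cohomology group is the direct sum of those of the pairs $(X^Z,\partial X^Z)$ with $Z\supset Y$ and $\dim Z=i$. The same holds in equivariant cohomology. It also holds after applying $/\!\!/T$, which preserves closed embeddings, unions and intersections of invariant closed subvarieties.

**(S2)** Pullback gives an isomorphism
$$M_Z:=H^*(X^Z/\!\!/T,\ \partial X^Z/\!\!/T)\ \cong\ H^*_{T/S_Z}(X^Z,\partial X^Z),$$
and the same holds over every open subset of $X/\!\!/T$. To see this, use (KN) to pass to compact tori. The group $T/S_Z$ has finite stabilizers off $\partial X^Z$. So, off $\partial X^Z$, the map from the Borel construction to the orbit space has $\mathbb Q$-acyclic fibres.

### A trace formula

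Now let $X=A^r$. Fix $w,w_1,\dots,w_r\in W$, with representatives $n,n_1,\dots,n_r$. Let $\sigma$ be the automorphism $(g_iT)_i\mapsto(ng_in_i^{-1}T)_i$ of $X$. For a graded mixed Hodge structure on which $\sigma$ acts, put
$$\tau(H^*)=\sum_{m,k}(-1)^mx^{k/2}\operatorname{tr}(\sigma\,|\,\operatorname{gr}_kH^m),$$
where $\operatorname{gr}_k$ is the graded piece of weight $k$. This is additive in long exact sequences. All representations here are rational, so it does not matter whether we use an element or its inverse.

**Lemma 5.**
$$\tau\big(H^*(X/\!\!/T)\big)=\sum_{Y\in\mathcal L^w}\frac{c_{Y,w}(x)}{\det(1-xw\,|\,\mathfrak t)}\ \tau\big(H^*(X^Y)\big).$$

*Proof.* Let $Z\in\mathcal L^w$. The torus $S_Z$ acts trivially on $X^Z$. After choosing a $w$-stable complement to $Z$ in $\mathfrak t$, (S2) gives a $\sigma$-equivariant isomorphism
$$H_T^*(X^Z,\partial X^Z)\cong M_Z\otimes\operatorname{Sym}Z^*,$$
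with $Z^*$ in degree $2$ and weight $2$.

In (S1), $\sigma$ permutes the summands as $w$ permutes the flats. Only $w$-stable flats contribute to the trace. Hence, for $Y\in\mathcal L^w$,
$$\tau(H^*(X/\!\!/T))=\sum_{Z\in\mathcal L^w}\tau(M_Z),\qquad \tau(H_T^*(X^Y))=\sum_{Z\in\mathcal L^w,\ Z\supset Y}\frac{\tau(M_Z)}{\det(1-xw\,|\,Z)}.$$
Multiply the second identity by $c_{Y,w}(x)$ and sum over $Y$. By (1),
$$\sum_{Y\in\mathcal L^w}c_{Y,w}(x)\,\tau(H_T^*(X^Y))=\tau(H^*(X/\!\!/T)).$$
Finally, $X^Y$ is a disjoint union of copies of $(L_Y/T)^r$, so it has no odd cohomology. Therefore $H^*_T(X^Y)$ is free over $\operatorname{Sym}\mathfrak t^*$, and its quotient by $\mathfrak t^*$ is $H^*(X^Y)$. This gives
$$\tau(H_T^*(X^Y))=\frac{\tau(H^*(X^Y))}{\det(1-xw\,|\,\mathfrak t)}.\qquad∎$$

### Proof of Theorem A

We first show that, for every connected reductive $G$,
$$\sum_{m,j,k}(-1)^mx^{j/2}z^k\dim\big(\operatorname{gr}_jH^m(\mathcal C_r)\otimes H^k(T^r)\big)^{W^r}=\Phi_G(x,z).\tag{4}$$

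By Lemma 1(a), the left side is the average over $(w,w_1,\dots,w_r)\in W^{r+1}$ of
$$\tau(H^*(X/\!\!/T))\prod_i\det(1+zw_i\,|\,\mathfrak t).$$
Insert Lemma 5, and fix $w$ and $Y$. Since $X^Y=(A^Y)^r$, the average of $\tau(H^*(X^Y))\prod_i\det(1+zw_i)$ over the $w_i$ is the $r$-th power of the bigraded trace of $w$ on
$$\big(H^*(A^Y)\otimes\Lambda\mathfrak t^*\big)^W\cong\big(H^*(L_Y/T)\otimes\Lambda\mathfrak t^*\big)^{W_Y}.$$
On the left, invariants are taken for the right action on $A^Y$ together with the natural action on $\Lambda\mathfrak t^*$, and $w$ acts by left translation on $A^Y$. The isomorphism is restriction to one component of $A^Y=(L_Y/T)\times_{W_Y}W$. On the right, $w$ then acts by conjugation on $L_Y/T$ and naturally on $\Lambda\mathfrak t^*$.

The ring $H^*(L_Y/T)$ is the coinvariant algebra of $W_Y$. Solomon's theorem [So] says that $(\operatorname{Sym}\mathfrak t^*\otimes\Lambda\mathfrak t^*)^{W_Y}$ is the exterior algebra on the $df_i$ over $(\operatorname{Sym}\mathfrak t^*)^{W_Y}$. So the displayed space is the exterior algebra on the $df_i$, and the trace is $\prod_i(1+\epsilon_izx^{d_i-1})$. This proves (4).

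Now suppose that the Lie algebra is simple of rank $\ell$. Since $(\Lambda\mathfrak t^*)^W=\mathbb Q$, the group $H^0(\mathcal C_r)$ contributes only the unit to (2), and only the term $1$ to (4).

By Theorem 2, every other term of (4) carries the sign $(-1)^\ell$. A monomial $x^jz^k$ comes from $H^{2j+\ell}(\mathcal C_r)\otimes H^k(T^r)$. It contributes a copy of $\mathbb Q(-j-k)$ to (2), in degree $2j+k+\ell$. This is the stated formula.

For $m,m'>0$, the cup product $H^m(\mathcal C_r)\otimes H^{m'}(\mathcal C_r)\to H^{m+m'}(\mathcal C_r)$ maps a pure structure of weight $m+m'-2\ell$ to one of weight $m+m'-\ell$. It is therefore zero. By (2), all products of positive-degree classes on $\mathfrak X_r(G)$ vanish.

For general $G$, the variety $\mathcal C_r$ and the group $W$ are the products of those of the $G_i$. The space $\mathfrak t$ is the direct sum of those of the $G_i$ and of $Z(G)^\circ$. The last assertion of the theorem follows from (2) and the Künneth formula. ∎

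## 5. Compactly supported cohomology is Hodge–Tate

Write $\mathfrak X=\mathfrak X_r(G)$. For a variety or quotient stack $\mathcal Y$ with a morphism $p:\mathcal Y\to\mathfrak X$, put
$$\mathcal H^*(\mathcal Y)=H^*_c(\mathfrak X,\ Rp_*\mathbb Q).$$
Define $\mathcal H^*$ of a pair by taking the fibre of the restriction map. These groups carry mixed Hodge structures by Saito's theory [Sa]. For stacks one uses, in each degree, a finite-dimensional approximation of the Borel construction.

Call $\mathcal Y$, or a pair, *good* if its $\mathcal H^*$ is Hodge–Tate. We must show that $\mathfrak X$ is good. Hodge–Tate structures are closed under subquotients, extensions and duals.

**Step 1. If $\mathcal E\to\mathcal Y$ is a principal bundle under a connected reductive group $H$, then $\mathcal E$ is good if and only if $\mathcal Y$ is good. The same holds for pairs.**

For $H=\mathbb G_m$, use the Gysin sequence
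$$\mathcal H^{m-2}(\mathcal Y)(-1)\to\mathcal H^m(\mathcal Y)\to\mathcal H^m(\mathcal E)\to\mathcal H^{m-1}(\mathcal Y)(-1)$$
and induction on $m$. The case of a torus follows by iteration.

In general, let $T_H$ be a maximal torus of $H$. By Leray–Hirsch, the direct image of $\mathbb Q$ under $\mathcal E/T_H\to\mathcal Y$ is a nonzero finite sum of complexes $\mathbb Q(-j)[-2j]$. This reduces the claim to the torus case.

The same argument applies with ordinary cohomology in place of $\mathcal H^*$.

**Step 2. For each flat $Y$, the variety $L_Y^r$ is good.**

Put $L=L_Y$, and let $\pi:[L^r/L]\to\mathfrak X_r(L)$ be the natural map. We use Kinjo's decomposition theorem [Ki]: if a smooth finite-type stack with affine diagonal has a good moduli space, with map $\pi$, then $R\pi_*\mathbb Q$ is pure. Thus
$$R\pi_*\mathbb Q\cong\bigoplus_i\mathcal P_i[-i],$$
where $\mathcal P_i$ is a polarizable pure Hodge module of weight $i$.

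The cohomology of $L^r$ is Hodge–Tate, by the Bruhat decomposition and Poincaré duality. By Step 1, so is $H^*([L^r/L])$. Hence so are its summands $H^*(\mathfrak X_r(L),\mathcal P_i)$.

A polarization identifies the Verdier dual of $\mathcal P_i$ with $\mathcal P_i(i)$. So $H^*_c(\mathfrak X_r(L),\mathcal P_i)$ is Hodge–Tate as well.

By Luna's theorem [Lu], the map $X^S/\!\!/N_G(S)\to X/\!\!/G$ is finite for any affine $G$-variety $X$ and reductive subgroup $S$. Taking $X=G^r$ and $S=S_Y$ shows that $\mathfrak X_r(L)\to\mathfrak X$ is finite. Therefore
$$\mathcal H^m([L^r/L])=\bigoplus_iH_c^{m-i}(\mathfrak X_r(L),\mathcal P_i).$$
So $[L^r/L]$ is good, and by Step 1 so is $L^r$.

**Step 3. Conclusion.**

Use the stratification of §4 for $X=G^r$, so that $X^Y=L_Y^r$. These subvarieties are good, and their family is closed under intersection. By Mayer–Vietoris and induction on the number of terms, every union of them is good. In particular, each pair $(X^Y,\partial X^Y)$ is good.

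By Step 1, the quotient of this pair by $T/S_Y$, as a pair of stacks, is good. Since (S2) holds over every open subset of $\mathfrak X$, it gives an isomorphism of direct images on $\mathfrak X$. So $(X^Y/\!\!/T,\ \partial X^Y/\!\!/T)$ is good. The filtration (S1) now shows that $X/\!\!/T$ is good.

By Lemma 1(a), the sheaf $\mathbb Q_{\mathfrak X}$ is the $W$-invariant summand of the direct image of $\mathbb Q_{X/\!\!/T}$. Hence $H_c^*(\mathfrak X)$ embeds in $\mathcal H^*(X/\!\!/T)$, and is Hodge–Tate. ∎

## 6. The $E$-polynomial

We begin with a formal identity. For a function $f$ of pairs, define
$$f^+(Z,w)=\frac1{|W_Z|}\sum_{v\in wW_Z}\ \sum_{Y\in\mathcal L^v,\ Y\supset Z}f(Y,v).$$

**Lemma 6.** $\big\langle c_{Y,w}(x)\,f^+(Y,w)\big\rangle=\big\langle\det(1-xw\,|\,Y)\,f(Y,w)\big\rangle$.

*Proof.* The polynomial $c_{Z,w}$ depends on $w$ only through its restriction to $Z$. So it is constant on $wW_Z$, and the left side equals
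$$\frac1{|W|}\sum_{v\in W}\ \sum_{Y\in\mathcal L^v}f(Y,v)\sum_{Z\in\mathcal L^v,\ Z\subset Y}c_{Z,v}(x).$$
Now apply (1). ∎

### Groups over finite fields

Let $H$ be a connected reductive group over $\mathbb F_q$, with Frobenius $F$. "Rational" means $F$-stable. A *Levi subgroup* is the centralizer of a torus; a rational one need not be a Levi factor of a rational parabolic.

Write $\operatorname{rk}$ for the $\mathbb F_q$-rank. For a rational parabolic or Levi subgroup $P$, let $s(P)$ be the $\mathbb F_q$-rank of the connected centre of its reductive quotient. A tuple $\rho\in L^r$ is *irreducible in $L$* if no proper parabolic subgroup of $L$, over $\overline{\mathbb F}_q$, contains it.

We use the following standard facts.

**(F1)** [Ri, BMR]. For $\rho\in H^r$, these conditions are equivalent:

- the orbit of $\rho$ is closed;
- every parabolic containing $\rho$ has a Levi factor containing $\rho$;
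- $\rho$ is irreducible in some Levi subgroup.

When they hold, $C_\rho=C_H(\rho)^\circ$ is reductive. The map $L\mapsto Z(L)^\circ$ is then a bijection from the Levi subgroups in which $\rho$ is irreducible to the maximal tori of $C_\rho$.

**(F2)** [Ke]. A rational tuple whose orbit is not closed lies in a proper rational parabolic subgroup.

**(F3)** [Ca, §§3.3–3.4]. The weights $|S^F|/|H^F|$ form a probability distribution on the rational maximal tori $S$ of $H$. Up to $H^F$-conjugacy, it is the distribution obtained by twisting a fixed torus by a uniformly random element of the Weyl group. Moreover,
$$\sum_S(-1)^{\operatorname{rk}S}=(-1)^{\operatorname{rk}H}q^{N(H)},$$
where $N(H)$ is the number of positive roots.

The next lemma is a numerical form of Serre's description of complete reducibility in terms of buildings [Se]. Its proof uses the projection argument from the Solomon–Tits theorem.

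**Lemma 7.** *For $\rho\in(H^F)^r$,*
$$\sum_{P}(-1)^{s(P)}=\sum_{L}(-1)^{s(L)},$$
*where $P$ runs over the rational parabolics containing $\rho$, and $L$ over the rational Levi subgroups in which $\rho$ is irreducible.*

*Proof.* Let $Q$ be minimal among the rational parabolics containing $\rho$, and let $U=R_u(Q)$. For $P$ in the left sum, the group
$$\operatorname{pr}(P)=(P\cap Q)R_u(P)\subset P$$
is again a rational parabolic containing $\rho$ [BT, §4]. We sum over the fibres of the idempotent map $\operatorname{pr}$.

Fix $P'$ in its image, and choose a maximal split torus of $H$ contained in $P'\cap Q$. The rational parabolics $P$ containing this torus correspond to the facets of its root arrangement. Larger parabolics correspond to faces, and $s(P)$ is the dimension of the facet. Choose a point $\nu$ in the facet of $Q$. If $\lambda$ lies in the facet of $P$, then $\lambda+\delta\nu$ lies in the facet of $\operatorname{pr}(P)$ for small $\delta>0$.

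We have $\operatorname{pr}(P')=P'$. By minimality of $Q$, we also have $(Q\cap P')U=Q$. These two identities say that the facets of $P'$ and $Q$ span the same subspace $V$.

The facet of $P'$ is cut out in $V$ by inequalities $\beta_1>0,\dots,\beta_m>0$, where the $\beta_i$ are roots that are linearly independent on $V$. No $\beta_i$ vanishes at $\nu$, since a root vanishing at $\nu$ vanishes on $V$.

The rational parabolics $P\supset P'$ correspond to the subsets $I\subset\{1,\dots,m\}$ of inequalities that become equalities. We have $s(P)=s(Q)-|I|$. Also, $\operatorname{pr}(P)=P'$ exactly when $\beta_i(\nu)>0$ for all $i\in I$.

So the signed sum over the fibre vanishes unless all $\beta_i(\nu)$ are negative, that is, unless $P'$ is opposite to $Q$. In that case it equals $(-1)^{s(Q)}$. Parabolics opposite to $Q$ correspond to Levi factors of $Q$ by intersection. Thus
$$\sum_P(-1)^{s(P)}=(-1)^{s(Q)}\,\#\{\text{rational Levi factors of }Q\text{ containing }\rho\}.\tag{5}$$

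Suppose such a Levi factor $M$ exists. By minimality of $Q$, no proper rational parabolic of $M$ contains $\rho$. By (F2) and (F1) applied to $M$, the tuple $\rho$ is irreducible in a Levi subgroup, so its $H$-orbit is closed. Consequently, if the orbit is not closed, both sides of the lemma vanish.

Now assume that the orbit is closed. By (F1), the set of Levi factors of $Q$ containing $\rho$ is nonempty. It is a torsor under $C_U(\rho)$. This unipotent group is connected, since it is contracted by a central cocharacter of such a Levi factor. By Lang's theorem, the count in (5) is $q^{\dim C_U(\rho)}$.

Let $M$ be a rational member of this set, and let $S_0$ be the maximal split torus of $Z(M)$, so that $M=C_H(S_0)$. Then $S_0$ is a maximal split torus of $C_\rho$. Indeed, a larger one would lie in $M$ and give a proper rational parabolic of $M$ containing $\rho$. Hence $s(Q)=\operatorname{rk}C_\rho$.

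The group $Q\cap C_\rho$ is a rational parabolic of $C_\rho$ with Levi factor $C_{C_\rho}(S_0)$. It is therefore a Borel subgroup, and its unipotent radical is $C_U(\rho)$. So (5) equals $(-1)^{\operatorname{rk}C_\rho}q^{N(C_\rho)}$. By (F1), and (F3) applied to $C_\rho$, this is the right side of the lemma. ∎

### Proof of the formula in Theorem C

Take the split form of $G$ over $\mathbb Z$. By Seshadri [Ses], the quotient $G^r/\!\!/G$ is of finite type over $\mathbb Z$, and its geometric points correspond to closed orbits. Its $\mathbb F_q$-points are therefore the $F$-stable closed orbits.

Let $L_{Y,w}$ be $L_Y$ with Frobenius twisted by $w$. For a connected reductive $\mathbb F_q$-group $L$, let $i(L)$ be the number of tuples in $(L^F)^r$ that are irreducible in $L$. Put
$$f(L)=(-1)^{s(L)}\frac{i(L)}{|L^F|}.$$

Any isomorphism invariant $\varphi$ of such groups gives a function of pairs, $\varphi(Y,w)=\varphi(L_{Y,w})$. For $H=L_{Z,w}$ we have
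$$\frac1{|H^F|}\sum_{L}|L^F|\,\varphi(L)=\varphi^+(Z,w),\tag{6}$$
where $L$ runs over the rational Levi subgroups of $H$. To prove this, write $|L^F|=\sum_{S\subset L}|S^F|$ by (F3), exchange the sums, and apply (F3) to $H$. The rational Levi subgroups of $H$ containing a maximal torus of type $v\in wW_Z$ are the $L_{Y,v}$ with $Y\in\mathcal L^v$ and $Y\supset Z$.

Sum Lemma 7 over all $\rho\in(H^F)^r$, and divide by $|H^F|$. By (6),
$$\sum_{[P]}(-1)^{s(P)}|P^F|^{r-1}=f^+(Z,w),$$
where the sum is over $H^F$-classes of rational parabolics. In the notation of §1, these classes are indexed by the $w'$-stable subsets $J\subset\Delta$. We have $s(P_J)=\dim(Z_J)^{w'}$, and the order formula [Ca, §2.9] gives
$$|P_J^F|=q^{N_Z}\prod_{(d,\epsilon)\in D(Z_J,w')}(q^d-\epsilon).$$
Therefore
$$f^+(Z,w)=a_{Z,w}(q).\tag{7}$$

Next let $O$ be an $F$-stable closed $G$-orbit. By Lang's theorem, the $G^F$-orbits in $O^F$ correspond to the $F$-conjugacy classes of the component group of a stabilizer. The class equation for that finite group gives
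$$\sum_{\rho\in O^F}|C_\rho^F|=|G^F|.$$
By (F1) and (F3), $|C_\rho^F|$ is the sum of $|(Z(L)^\circ)^F|$ over the rational Levi subgroups $L$ in which $\rho$ is irreducible. Summing over all $O$, we obtain
$$\#\mathfrak X_r(G)(\mathbb F_q)=\frac1{|G^F|}\sum_L|(Z(L)^\circ)^F|\ i(L).$$
For $L=L_{Y,w}$,
$$(-1)^{s(L)}|(Z(L)^\circ)^F|=(-1)^{\dim Y^w}\det(q-w\,|\,Y)=\det(1-qw\,|\,Y).$$
Now apply (6) with $H=G$, then Lemma 6, then (7):
$$\#\mathfrak X_r(G)(\mathbb F_q)=\big\langle\det(1-qw\,|\,Y)\,f(Y,w)\big\rangle=\big\langle c_{Y,w}(q)\,a_{Y,w}(q)\big\rangle .$$

This is a single polynomial in $q$, valid for all prime powers. By Katz's theorem [Ka], such a counting polynomial is the $E$-polynomial of the complex variety. Together with §5, this proves Theorem C. ∎

## 7. Proof of Corollary B

By (4), $\Phi_{\mathrm{GL}_n}=(1+z)^r\Phi_{\mathrm{SL}_n}$. So we work with $\mathrm{GL}_n$. Its flats are the set partitions of $\{1,\dots,n\}$, with larger flats corresponding to finer partitions.

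Given a sequence $u=(u_k)_{k\ge1}$ of series in $x,y$, define
$$u(Y,w)=\prod\psi_e(u_k).$$
The product is over the cycles of $w$ on the set of blocks of $Y$, where $e$ is the length of the cycle and $k$ is the size of its blocks. On $ek$ points there are $(ek)!/e$ pairs $(Y,w)$ consisting of a single such cycle. The exponential formula therefore gives
$$\operatorname{Exp}\Big(\sum_{k\ge1}u_ks^k\Big)=1+\sum_{n\ge1}\langle u\rangle_{\mathrm{GL}_n}\,s^n.\tag{8}$$

Put $g_n=\prod_{i=1}^n(1-yx^{i-1})^r/(1-x^i)$, and define $b_n$ by $\sum_{n\ge1} b_ns^n=\operatorname{Log}\sum_{n\ge0} g_ns^n$.

We claim that $b^+=g$ as functions of pairs. Both sides are multiplicative over cycles of blocks, so consider one cycle of $e$ blocks of size $k$. For $v\in wW_Y$, the $v$-stable refinements correspond to the $v^e$-stable partitions of one block. As $v$ varies, the restriction of $v^e$ to that block is uniformly distributed in the symmetric group on $k$ letters. By (8), the average is $\psi_e(g_k)$, as claimed.

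For the same cycle, $D(Y,w)$ consists of the pairs $(d,\epsilon)$ with $1\le d\le k$ and $\epsilon^e=1$. By Molien's formula, the average of $1/\det(1-xv\,|\,\mathfrak t)$ over $v\in wW_Y$ is $\prod_{(d,\epsilon)\in D(Y,w)}(1-\epsilon x^d)^{-1}$. The definition of $\Phi$ and Lemma 6 now give
$$\Phi_{\mathrm{GL}_n}(x,-y)=\big\langle c_{Y,w}(x)\,g(Y,w)\big\rangle=\big\langle\det(1-xw\,|\,Y)\,b(Y,w)\big\rangle .$$
Finally, $\det(1-xw\,|\,Y)=\prod(1-x^e)$, the product being over the cycles of blocks. Applying (8) with $u_k=(1-x)b_k$ finishes the proof. ∎

## References

- [Ba1] T. Baird, *The moduli space of flat G-bundles over a nonorientable surface*, PhD thesis, University of Toronto, 2008.
- [Ba2] T. Baird, Cohomology of the space of commuting n-tuples in a compact Lie group, *Algebr. Geom. Topol.* 7 (2007).
- [BMR] M. Bate, B. Martin, G. Röhrle, A geometric approach to complete reducibility, *Invent. Math.* 161 (2005).
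- [BT] A. Borel, J. Tits, Groupes réductifs, *Publ. Math. IHÉS* 27 (1965).
- [Ca] R. Carter, *Finite Groups of Lie Type*, Wiley, 1985.
- [CL] S. Cavazos, S. Lawton, E-polynomial of SL₂(ℂ)-character varieties of free groups, *Int. J. Math.* 25 (2014).
- [De] P. Deligne, Théorie de Hodge III, *Publ. Math. IHÉS* 44 (1974).
- [FL] C. Florentino, S. Lawton, The topology of moduli spaces of free group representations, *Math. Ann.* 345 (2009).
- [FLR] C. Florentino, S. Lawton, D. Ramras, Homotopy groups of free group character varieties, arXiv:1412.0272.
- [FNZ] C. Florentino, A. Nozad, A. Zamora, Serre polynomials of SLₙ- and PGLₙ-character varieties of free groups, *J. Geom. Phys.* 161 (2021), arXiv:1912.05852.
- [GMM] Á. González-Prieto, J. Martínez, V. Muñoz, Character varieties of torus links, arXiv:2402.12286.
- [GZ] Á. González-Prieto, A. Zamora, Root data in character varieties, arXiv:2408.03111.
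- [HS] M. Hughes, E. Swartz, Quotients of spheres by linear actions of tori, arXiv preprint, 2012.
- [Ka] N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, Mixed Hodge polynomials of character varieties, *Invent. Math.* 174 (2008).
- [Ke] G. Kempf, Instability in invariant theory, *Ann. of Math.* 108 (1978).
- [Ki] T. Kinjo, Decomposition theorem for good moduli morphisms, arXiv:2407.06160.
- [La] T. Lawson, The Bott cofiber sequence in deformation K-theory and simultaneous similarity in U(n), *Math. Proc. Cambridge Philos. Soc.* 146 (2009).
- [LM] S. Lawton, V. Muñoz, E-polynomial of the SL(3,ℂ)-character variety of free groups, *Pacific J. Math.* 282 (2016).
- [Lu] D. Luna, Adhérences d'orbite et invariants, *Invent. Math.* 29 (1975).
- [MR] S. Mozgovoy, M. Reineke, Arithmetic of character varieties of free groups, arXiv:1402.6923.
- [Ne] A. Neeman, The topology of quotient varieties, *Ann. of Math.* 122 (1985).
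- [Ol] R. Oliver, A proof of the Conner conjecture, *Ann. of Math.* 103 (1976).
- [Ri] R. Richardson, Conjugacy classes of n-tuples in Lie algebras and algebraic groups, *Duke Math. J.* 57 (1988).
- [Sa] M. Saito, Mixed Hodge modules, *Publ. RIMS* 26 (1990).
- [Sc] G. Schwarz, The topology of algebraic quotients, in *Topological Methods in Algebraic Transformation Groups*, Birkhäuser, 1989.
- [Se] J.-P. Serre, Complète réductibilité, Séminaire Bourbaki, exposé 932, *Astérisque* 299 (2005).
- [Ses] C. S. Seshadri, Geometric reductivity over arbitrary base, *Adv. Math.* 26 (1977).
- [So] L. Solomon, Invariants of finite reflection groups, *Nagoya Math. J.* 22 (1963).
- [Za] A. Zamora, e-polynomials of character varieties, arXiv:2606.26767.
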